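\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\def\QED{\quad\hbox{\hskip 4pt\vrule width 5pt height 6pt depth 1.5pt}}
\newcommand{\e}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Proof}{\noindent\textbf{Proof.} }

\begin{document}

\title{Semi-classical bounds for the higher eigenvalues of a Fokker--Planck operator with arbitrary drift, and the Batchelor scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spectrum of $-\e\Delta-b\cdot\nabla+c$ on a compact Riemannian manifold of dimension $m$, for small $\e$. The field $b$ is $C^2$, and nothing is assumed about its dynamics. We prove that the real part of the $k$-th eigenvalue exceeds the first eigenvalue by at most $C_m\Lambda k^{1/m}$, where $\Lambda$ bounds the stretching rate of the flow and the oscillation of $c$. This holds for all $\e$ outside a set of logarithmic density zero. For the spectral gap with $c=0$, the exceptional values in $(0,h)$ have measure $O(h^{9/8})$. When $b$ has a closed orbit there are no small exceptional values, and a fixed strip contains at least a power of $1/\e$ eigenvalues.

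The bound on the gap extends to almost every time-periodic incompressible field. It follows that, outside the exceptional diffusivities, a typical scalar stirred by any steady incompressible flow, or by almost any periodic one, is on time average not mixed below the Batchelor scale $\sqrt{\e/\Lambda}$.
\end{abstract}

\tableofcontents

\section{Introduction}

A particle which is carried by a vector field and shaken by a weak noise forgets in the long run where it started. The first eigenfunction of the Fokker--Planck operator tells where the particle is then to be found. The next eigenvalues tell how fast it forgets.

Without drift, the rate of forgetting is proportional to the diffusion constant $\e$. A chaotic drift can keep it bounded away from zero as $\e\to0$. One expects that it can do no more: the particle should not forget much faster than the flow separates nearby points. We prove this for an arbitrary drift, except possibly at a thin set of values of $\e$.

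\subsubsection*{Formulation of the eigenvalue problem}

Let $(V,g)$ be a compact connected Riemannian manifold without boundary, of dimension $m\geq2$. Given a $C^2$ vector field $b$ and a real $C^1$ killing potential $c$, consider
\[
L_\e=-\e\Delta-b\cdot\nabla+c,\qquad \Delta=\dv\nabla .
\]
Up to the sign of $b$, this is the operator studied by Holcman and Kupka \cite{HK}. We list its eigenvalues with algebraic multiplicity, so that
\[
\lambda_0(\e)<\re\lambda_1(\e)\leq\re\lambda_2(\e)\leq\dots
\]
By the Krein--Rutman theorem and the maximum principle, $\lambda_0$ is real and simple and lies in $[\min c,\max c]$. The kernel of $e^{-tL_\e}$ has the form
\[
p_\e(t,x,y)=e^{-\lambda_0t}\big(u_\e(x)u_\e^*(y)+\text{remainder}\big),
\]
where $u_\e,u_\e^*$ are the first eigenfunctions of $L_\e$ and of its adjoint. The exponential rate of decay of the remainder is the \emph{spectral gap}
\[
\gamma(\e)=\re\lambda_1(\e)-\lambda_0(\e).
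\]
The question is whether $\gamma(\e)$, and more generally $\re\lambda_k(\e)$, stays bounded as $\e\to0$.

Since $L_\e$ is far from normal, there is no min-max principle, and approximate eigenfunctions do not yield eigenvalues. In discrete time the answer is negative. If a hyperbolic automorphism of the torus is alternated with $e^{\e\Delta}$, the resulting operator has spectral radius zero on functions of mean zero, so its gap is infinite (see \cite{FW} for this model).

\subsubsection*{Earlier results on the spectrum}

For fields with a hyperbolic recurrent set, Kifer \cite{K80,K90} identified the limit of $\lambda_0$ with a topological pressure. See \cite{BC} for recent results on hyperbolic sets. Holcman and Kupka \cite{HK} studied the concentration of the first eigenfunction for Morse--Smale fields. Their list of open problems includes the rest of the spectrum, fields with polycycles, and Hamiltonian fields.

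The higher eigenvalues are understood under strong assumptions on the dynamics. For the gradient of a Morse function they converge to those of harmonic oscillators at the critical points \cite{Si83}. For an Anosov flow they converge to the Pollicott--Ruelle resonances \cite{DZ}, and infinitely many resonances lie in a strip \cite{JZ}. For a general divergence-free field and $c=0$, it is known that $\gamma(\e)/\e\to\infty$ exactly when $b\cdot\nabla$ has no nonconstant eigenfunction in $H^1$ (\cite{FHPS}; see also \cite{CKRZ}). We know of no earlier upper bound on $\gamma(\e)$ which is independent of $\e$ and free of dynamical assumptions.

\subsubsection*{The Batchelor scale}

When $\dv b=0$ and $c=0$, the gap is the final rate of decay of a passive scalar stirred by $b$. Batchelor \cite{Ba} argued that stretching at rate $\Lambda$ is balanced by diffusion at the length $\sqrt{\e/\Lambda}$. On the basis of numerical experiments, Miles and Doering \cite{MD} proposed that this length limits mixing, so that the rate of decay is at most of order $\Lambda$ however small $\e$ is. This is often called the Batchelor scale conjecture.

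The general lower bound for solutions is only doubly exponential in time \cite{Po,MD}. For fields with arbitrary dependence on time, particular solutions can indeed decay faster than exponentially \cite{Ro}. For stochastic Navier--Stokes flows the rate has been bounded by a negative power of $\e$ \cite{HPRY}, and a bound independent of $\e$ is known for particular flows which are white in time \cite{CC}. The results below concern deterministic flows. In short:

\bigskip

{\bf\emph{``Whatever the dynamics of the drift, for most small values of $\e$ the low eigenvalues of $L_\e$ stay in a strip whose width is set by the stretching rate of the flow and by the potential. A single closed orbit makes this true for all small $\e$.''}}

\subsection{Notations and Assumptions}\label{notat}

The flow of $b$ is $\phi_t$. We call $\Lambda>0$ an \emph{admissible rate} if $\Lambda\geq\max c-\min c$ and, for some constant $K$,
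\begin{equation}\label{rate}
\|D\phi_t(x)\|\leq Ke^{\Lambda|t|}\qquad(x\in V,\ t\in\mathbb R).
\end{equation}
Inequality (\ref{rate}) holds for every $\Lambda\geq\|\nabla b\|_\infty$. It also holds for every $\Lambda$ strictly larger than the supremum of the absolute values of the Lyapunov exponents.

A \emph{critical point} is a zero of $b$. A \emph{sink} is an attracting hyperbolic critical point. A \emph{cycle} is a nonconstant closed orbit, which need not be hyperbolic or isolated. For a critical point $P$, we denote by $\pi_P$ the sum of the positive real parts of the eigenvalues of $Db(P)$. For a cycle $\Gamma$ of period $T_\Gamma$, let $\kappa_1,\dots,\kappa_m$ be the eigenvalues of $D\phi_{T_\Gamma}$ at one of its points, and let $\langle c\rangle_\Gamma$ be the time average of $c$ along it. We put
\[
\pi_\Gamma=\frac1{T_\Gamma}\sum_i\log\max(1,|\kappa_i|),\qquad TP(\Gamma)=\pi_\Gamma+\langle c\rangle_\Gamma .
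\]
Following \cite{HK}, we call $TP(\Gamma)$ the topological pressure of the cycle.

The Lebesgue measure of $E\subset\mathbb R$ is $|E|$. Constants $C_m$ depend only on $m$. If a list of eigenvalues is finite, the missing real parts are taken to be $+\infty$.

\section{Main Results}

\begin{theorem}\label{th1}
There is a constant $C_m$ with the following property. Let $b$ be any $C^2$ field, $c$ any $C^1$ potential, $\Lambda$ an admissible rate and $k\geq1$. Let $E_k$ be the set of $\e\in(0,1)$ for which the inequality
\[
\re\lambda_k(\e)\leq\lambda_0(\e)+C_m\Lambda\,k^{1/m}
\]
fails.
\begin{enumerate}
\item For small $h$, the ratio of any two elements of $E_k\cap[h^2,h]$ is at most $800m$. In particular
\[
\int_{E_k\cap[h,1]}\frac{d\e}{\e}=O\big(\log\log(1/h)\big).
\]
\item If $b$ has a cycle or a nonhyperbolic critical point, then $E_k$ does not accumulate at $0$.
\item In every case, and with no exceptional set, $\re\lambda_k(\e)=o(\log(1/\e))$.
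\end{enumerate}
\end{theorem}

For the gap of the diffusion without killing, the exceptional set is much smaller and the estimate is uniform in the field.

\begin{theorem}\label{th2}
There is a constant $C_m$ with the following property. Let $c=0$, let $b$ be any $C^2$ field with admissible rate $\Lambda$, and put $E=\{\e:\gamma(\e)>C_m\Lambda\}$. Then
\[
\operatorname{diam}\big(E\cap[h,2h]\big)\leq\Lambda^{-1/8}h^{9/8}\qquad(0<h\leq h_0),
\]
where $h_0$ depends only on $(V,g)$, on the constants $\Lambda,K$ of (\ref{rate}), and on a bound for $\|b\|_{C^2}$. In particular $|E\cap(0,h)|=O(h^{9/8})$. If $b$ has a cycle, a nonhyperbolic critical point or a sink, then $E$ does not accumulate at $0$.
\end{theorem}

A cycle gives an explicit strip, and many eigenvalues in it. Let $N_\e(A)$ be the number of indices $j$ with $\re\lambda_j(\e)\leq\lambda_0(\e)+A$.

\begin{theorem}\label{th3}
Let $\Gamma$ be a cycle of $b$ and $d_\Gamma=TP(\Gamma)-\liminf_{\e\to0}\lambda_0(\e)$. Then $d_\Gamma\geq0$, and for every $A>m\,d_\Gamma$,
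\[
\liminf_{\e\to0}\frac{\log N_\e(A)}{\log(1/\e)}\geq\frac{A-m\,d_\Gamma}{2(A-d_\Gamma)} .
\]
In particular, if $c=0$, then $\limsup_{\e\to0}\re\lambda_k(\e)\leq m\,\pi_\Gamma$ for every $k$.
\end{theorem}

Next consider the equation of a passive scalar,
\begin{equation}\label{scalar}
\partial_t\theta+b\cdot\nabla\theta=\e\Delta\theta,\qquad\dv b=0,
\end{equation}
where $b$ may be periodic in time, of period $\tau$. We write the nonzero eigenv, of its period operator as $e^{-\tau\lambda_j}$, with $\lambda_0=0$, and put $\gamma(\e)=\re\lambda_1$. For a steady field this is the gap defined above.

\begin{theorem}\label{th4}
Let $\mathbf P$ be a Gaussian measure, with any mean, on the space of divergence-free fields of class $C^3$ on $(\mathbb R/\tau\mathbb Z)\times V$. Assume that its Cameron--Martin space contains all such fields of class $C^s$, for some integer $s\geq3$. Then for $\mathbf P$-almost every $b$, the set
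\[
E=\{\e:\gamma(\e)>C_{m,s}\|\nabla b\|_\infty\}
\]
satisfies $|E\cap(0,h)|=O(h^{9/8})$. The constant $C_{m,s}$ depends only on $m$ and $s$.
\end{theorem}

For example, $\mathbf P$ can be the law of a given field plus an arbitrarily small random Fourier series whose coefficients decay like a high power.

\begin{coro}\label{batch}
Let $b$ be a steady divergence-free $C^2$ field with admissible rate $\Lambda$, or a periodic field which satisfies the conclusion of Theorem \ref{th4}, with $\Lambda=\|\nabla b\|_\infty$. Let $E$ and $C$ be the corresponding exceptional set and constant, and let $\e\notin E$. Then for all initial data of mean zero in $L^2$, outside a proper closed subspace, the solution of (\ref{scalar}) satisfies
\[
\lim_{t\to\infty}\frac1t\log\|\theta(t)\|_{L^2}\geq-C\Lambda,\qquad
\liminf_{t\to\infty}\frac1t\int_0^t\frac{\|\theta(s)\|_{\dot H^{-1}}}{\|\theta(s)\|_{L^2}}\,ds\geq\sqrt{\frac{\e}{C\Lambda}} .
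\]
\end{coro}

\noindent\textbf{Remarks.}

1. The orders of magnitude cannot be improved. For the gradient of a Morse function, the limit of $\lambda_k$ grows like $k^{1/m}$ \cite{Si83}. For contact Anosov flows with $c=0$, it follows from \cite{DZ} that the gap is bounded below independently of $\e$.

2. By Pugh's general density theorem \cite{Pu}, the fields which have a hyperbolic cycle or a sink form a $C^1$ open and dense set. For all of them the bound of Theorem \ref{th2} holds for every small $\e$. We have not been able to remove the exceptional set for every field; see Section \ref{open}.

3. Some restriction on the initial datum is needed in Corollary \ref{batch}, since high eigenfunctions decay faster.

4. The eigenfunctions produced above concentrate in the sense of \cite{HK}. Let $\mathcal L$ be a $C^2$ function with $\Psi=-\frac14(|\nabla\mathcal L|^2+2b\cdot\nabla\mathcal L)\geq0$. If $L_\e u=\lambda u$, then $v=e^{-\mathcal L/2\e}u$ solves
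\[
-\e\Delta v-(b+\nabla\mathcal L)\cdot\nabla v+\big(c-\tfrac12\Delta\mathcal L+\e^{-1}\Psi\big)v=\lambda v .
\]
Multiplying by $\bar v$ and taking real parts gives $\int\Psi|v|^2\leq\e(C+\re\lambda)\int|v|^2$. By part 3 of Theorem \ref{th1}, for each fixed $k$ the limits of the normalized measures $|v|^2dV_g$ associated with $\lambda_k$ are carried by $\{\Psi=0\}$. For the special Lyapunov functions of \cite{HK}, this is the recurrent set.

\subsection{Description of the method}

We use the trace $Z_\e(t)=\sum_je^{-t\lambda_j}$. Take $c=0$ for simplicity. The number of eigenvalues which matter is at most a power of $1/\e$. A large gap therefore forces $Z_\e(t)$ to be very close to $1$ as soon as $t$ is a \emph{small} multiple of $\log(1/\e)$. At such times the kernel is still a narrow Gaussian about the deterministic trajectory, whatever the dynamics.

The trace then has three possible sources. A cycle, or any nearly degenerate fixed point of $\phi_t$, contributes a positive power of $1/\e$, which is too much. The nondegenerate critical points contribute an explicit function of $t$ which does not depend on $\e$, and we show that this function cannot stay close to $1$. Finally there are trajectories which almost close up but do not. We cannot compute their contribution, but it increases steeply with $\e$. It can therefore supply the missing amount only for $\e$ in a very short interval.

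The principle that a closed orbit forces spectrum into a strip through a trace formula comes from scattering theory \cite{SZ}. Jin and Zworski \cite{JZ} applied it to the resonances of Anosov flows, and theirs is the closest earlier work. Weak noise expansions of the trace near isolated orbits appear in \cite{CDMV,Ga}. Our lower bound near a cycle is of the type used by Kifer \cite{K80}. Lemma \ref{turan} is a case of Tur\'an's method of power sums \cite{Tu}. The idea of estimating a probability by perturbing one periodic orbit at a time is found in \cite{KH}.

\section{The trace at logarithmic times}\label{trace}

Subtracting $\min c$ from $L_\e$ and dividing by $\Lambda$, we may take $\Lambda=1$. In this section $b$ is steady or periodic in time, $\phi_{s,t}$ is its flow from time $s$ to time $t$, and $\phi_t=\phi_{0,t}$. We assume
\begin{equation}\label{H}
\|b\|_{C^2}+\|c\|_{C^1}\leq K,\qquad0\leq c\leq1,\qquad\|D\phi_{s,t}\|\leq Ke^{|t-s|}.
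\end{equation}
Unless we say otherwise, the constants $C$, the symbols $O(\cdot)$ and the meaning of ``small'' depend only on $(V,g)$, on $K$, and on the period if there is one. As a function of $(t,y)$, the kernel $p_\e(t,x,y)$ solves
\begin{equation}\label{fpe}
\partial_tp-\e\Delta p+\dv(bp)+cp=0,\qquad p|_{t=0}=\delta_x .
\end{equation}

\subsection{Gaussian approximation of the kernel}

Fix $x$, and put $x_t=\phi_t(x)$ and $\Phi_{s,t}=D\phi_{s,t}(x_s)$. On $T_{x_t}V$ define
\[
Q_t(x)=\int_0^t\Phi_{s,t}\Phi_{s,t}^*\,ds .
\]
With $\underline t=\min(t,1)$, assumption (\ref{H}) gives
\begin{equation}\label{Q}
C^{-1}\underline t\;I\leq Q_t(x)\leq C\,\underline t\,e^{2t}I .
\end{equation}
Let $0\leq\chi\leq1$ be a smooth cut-off, equal to $1$ near $0$ and supported below the injectivity radius. With $v=\exp_{x_t}^{-1}y$, set
\[
G_\e(t,x,y)=\frac{\chi(|v|)\,e^{-\int_0^tc(x_s)ds}}{(4\pi\e)^{m/2}\sqrt{\det Q_t(x)}}\,
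\exp\Big(-\frac{\langle Q_t(x)^{-1}v,v\rangle}{4\e}\Big).
\]

\begin{prop}\label{gauss}
For small $\e$, all $x,y\in V$ and $0<t\leq\frac1{20}\log(1/\e)$,
\[
|p_\e(t,x,y)-G_\e(t,x,y)|\leq\e^{1/4}G_\e(t,x,y)+\e .
\]
\end{prop}

The proof is given in the Appendix. It matters that the main error is a relative one, because the tails of the Gaussian can contribute to the trace.

\subsection{The trace and the eigenvalues}

Put $Z_\e(t)=\int_Vp_\e(t,x,x)\,dV_g$. In the steady case let $t_1=1$. In the periodic case let $t_1$ be the first multiple of the period which is at least $1$, and restrict $t$ to multiples of the period.

\begin{lem}\label{spec}
For small $\e$, $t\geq2t_1$ and $A\geq0$,
\[
Z_\e(t)=\sum_je^{-t\lambda_j},\qquad
\sum_{\re\lambda_j\geq A}e^{-t\re\lambda_j}\leq C\e^{-m/2}e^{-A(t-2t_1)} .
\]
\end{lem}

\Proof The evolution operator is the product of two operators with continuous kernels. Hence it is of trace class, with trace $Z_\e(t)$. The identity is Lidskii's theorem, that the trace is the sum of the eigenvalues \cite{Si05}. By the inequality of Schur and Weyl \cite{Si05}, the sum of the squared moduli of the eigenvalues is at most the squared Hilbert--Schmidt norm. Now $\int p_\e(t_1,x,y)\,dV_g(y)\leq1$, and $p_\e(t_1,x,y)\leq C\e^{-m/2}$ by Proposition \ref{gauss}. Thus $\sum_je^{-2t_1\re\lambda_j}\leq C\e^{-m/2}$, which implies the estimate. \QED

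\subsection{Structure of a trace which is not large}

From now on $h$ is small, and
\[
\ell=\log(1/h),\qquad\delta=\frac1{800m}.
\]
In this subsection $1\leq t\leq\delta\ell$, so that $e^t\leq h^{-\delta}$. On the diagonal we write
\[
G_\e(t,x,x)=\e^{-m/2}a_t(x)e^{-S_t(x)/\e},\qquad S_t(x)=\tfrac14\langle Q_t(x)^{-1}v,v\rangle,
\]
where $v=\exp_{\phi_t(x)}^{-1}x$. We put $S_t=+\infty$ where the cut-off vanishes. Neither $a_t$ nor $S_t$ depends on $\e$. By (\ref{Q}),
\begin{equation}\label{aS}
0\leq a_t\leq C,\qquad S_t(x)\geq C^{-1}e^{-2t}d_g(x,\phi_t(x))^2 .
\end{equation}

\begin{lem}\label{lin}
Let $d_g(x_0,\phi_t(x_0))\leq h^{0.47}$. In normal coordinates $w$ centered at $x_0$, put $v_0=\phi_t(0)$, $M=D\phi_t(0)-I$ and $Q=Q_t(x_0)$. For $|w|\leq3h^{0.47}$ we have $\|D^2\phi_t(w)\|\leq Ce^{2t}$, and
\[
S_t(w)=\tfrac14\big|Q^{-1/2}(v_0+Mw)\big|^2+O(h^{1.4}),\qquad a_t(w)=a_t(0)\big(1+O(h^{0.4})\big).
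\]
\end{lem}

\Proof The equation of second variations and (\ref{H}) give
\[
\|\nabla D\phi_{s,t}\|\leq C\int_s^te^{t-u}e^{2(u-s)}du\leq Ce^{2(t-s)} .
\]
Hence the derivative of $Q_t$ with respect to $x$ is $O(e^{3t})$. Since $Q_t\geq C^{-1}I$, the same is true of $Q_t^{-1}$ and $\log\det Q_t$. The derivative of $\int_0^tc(x_s)ds$ is $O(e^t)$. In the chart, $|v|\leq Ce^th^{0.47}$, so the cut-off equals $1$, and
\[
-v=v_0+Mw+O(e^{2t}h^{0.94}).
\]
The error in $S_t$ is therefore $O(e^{5t}h^{1.41})$, and the error in $\log a_t$ is $O(e^{3t}h^{0.47})$. \QED

\bigskip

A fixed point $P$ of $\phi_t$ is \emph{nondegenerate} if $I-D\phi_t(P)$ is invertible. Define
\[
F(t)=\sum_{\phi_t(P)=P}\frac{e^{-\int_0^tc(\phi_s(P))ds}}{|\det(I-D\phi_t(P))|},
\]
with $F(t)=+\infty$ if some fixed point is degenerate.

\begin{prop}\label{struct}
Suppose that $Z_\e(t)\leq h^{-1/1000}$ for some $\e\in[h,2h]$.
\begin{enumerate}
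\item The fixed points $P$ of $\phi_t$ are nondegenerate. The balls $B_P(h^{0.47})$ are disjoint, and on each of them
\[
d_g(x,\phi_t(x))\geq\tfrac14h^{0.01}d_g(x,P).
\]
\item On the complement $W$ of these balls, $S_t\geq h\ell/400$.
\item For every $\e\in[h,2h]$,
\[
Z_\e(t)=\big(1+O(h^{1/4})\big)\big(F(t)+R_\e(t)\big)+O(h),
\]
where $R_\e(t)=\e^{-m/2}\int_Wa_te^{-S_t/\e}dV_g$.
\end{enumerate}
\end{prop}

\Proof Call $x_0$ \emph{active} if $S_t(x_0)\leq h\ell/400$. Every fixed point is active. By (\ref{aS}), an active point satisfies $|v_0|\leq h^{0.49}$, so Lemma \ref{lin} applies to it. We claim that
\begin{equation}\label{Minv}
|Mw|\geq h^{0.01}|w|\quad\text{for all }w .
\end{equation}
If not, choose orthonormal coordinates with $|Me_1|\leq h^{0.01}$, and consider the box
\[
|w_1|\leq h^{0.49},\qquad|w_i|\leq e^{-t}h^{1/2}\quad(2\leq i\leq m).
\]
On it $|Mw|\leq Ch^{1/2}$, and so $S_t(w)\leq2S_t(0)+Ch\leq h\ell/200+Ch$. Moreover $a_t\geq C^{-1}e^{-(m+1)t}$ there. Integrating over the box and using Proposition \ref{gauss}, we find
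\[
Z_\e(t)+Ch\geq C^{-1}h^{-0.01}\,e^{-2mt}\,h^{1/200}\geq C^{-1}h^{-1/400}.
\]
This contradicts the hypothesis, and proves (\ref{Minv}).

Put $f(w)=\phi_t(w)-w$. For $|w|\leq3h^{0.47}$,
\[
\|M^{-1}Df(w)-I\|\leq Ce^{2t}h^{0.46}\leq\tfrac12 .
\]
Hence $|f(w)-f(w')|\geq\frac12h^{0.01}|w-w'|$ on this ball. Since $|M^{-1}v_0|\leq h^{0.48}$, the contraction $w\mapsto w-M^{-1}f(w)$ produces a zero of $f$ with $|w|\leq2h^{0.48}$. The first fact, applied at the fixed points, gives part 1. The second shows that every active point lies in one of the balls, which is part 2.

To integrate $G_\e(t,x,x)$ over $B_P(h^{0.47})$, use Lemma \ref{lin} with $v_0=0$ and the variable $\e^{-1/2}Q^{-1/2}Mw$. By (\ref{Q}) and (\ref{Minv}), the range of this variable contains the ball of radius $h^{-0.01}$. So the Gaussian tail is negligible, and the integral is $1+O(h^{0.4})$ times the term of $F(t)$ indexed by $P$. Part 3 now follows from Proposition \ref{gauss}. \QED

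\begin{coro}\label{two}
If $|Z_\e(t)-1|\leq h$ for one value $\e\in[h,2h]$, then $F(t)\leq1+Ch^{1/4}$. If this holds for two values in $[h,2h]$ which are at least $h^{9/8}$ apart, then
\[
|F(t)-1|\leq Ch^{1/8}.
\]
\end{coro}

\Proof At each such value, $F(t)+R_\e(t)=1+O(h^{1/4})$. Since $R_\e\geq0$, the first statement follows. By part 2 of Proposition \ref{struct}, on $[h,2h]$ we have
\[
\e\,\partial_\e R_\e(t)\geq\Big(\frac\ell{800}-\frac m2\Big)R_\e(t)\geq R_\e(t).
\]
Thus $R_\e(t)/\e$ is nondecreasing. If $\e_1<\e_2$ are the two values, then
\[
\tfrac12h^{1/8}R_{\e_1}(t)\leq\frac{\e_2-\e_1}{\e_1}R_{\e_1}(t)\leq R_{\e_2}(t)-R_{\e_1}(t)\leq Ch^{1/4}.
\]
Hence $R_{\e_1}(t)\leq Ch^{1/8}$, and the second statement follows. \QED

\section{The case of critical points}

In this section $b$ is steady and satisfies (\ref{H}). If $\phi_t(P)=P$, then $D\phi_t(P)b(P)=b(P)$. So a nondegenerate fixed point is a critical point, and when $F(t)$ is finite it equals
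\[
F_0(t)=\sum_{b(P)=0}f_P(t),\qquad f_P(t)=e^{-tc(P)}\prod_{i=1}^m|1-e^{t\nu_i}|^{-1}.
\]
Here $\nu_1,\dots,\nu_m$ are the eigenvalues of $Db(P)$. By (\ref{H}), $|\re\nu_i|\leq1$. Choosing $\nu_i'=\pm\nu_i$ with $\re\nu_i'\geq0$, we have
\begin{equation}\label{fP}
f_P(t)=e^{-t(c(P)+\pi_P)}\prod_i|1-e^{-t\nu_i'}|^{-1}.
\end{equation}

\subsection{The critical points cannot imitate $k$ eigenvalues}

Fix $k\geq1$ and put $\Theta=3mk^{1/m}$. In this subsection and the next, constants may depend on $b$, $c$ and $k$.

\begin{lem}\label{turan}
Assume that all critical points are hyperbolic; there may be none. There is $N_0$ with the following property. Let $N\geq N_0$ be an integer. Let $(\lambda_j)$ be a family of at most $k$ numbers with nonnegative real parts, one of which lies in $[0,1]$. Then for some integer $t\in[N,2N]$,
\[
\Big|F_0(t)-\sum_je^{-t\lambda_j}\Big|>e^{-3\Theta N}.
\]
\end{lem}

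\Proof There are finitely many critical points. The product $\prod_i(1-e^{-t\nu_i'})$ is real and positive. Expanding (\ref{fP}) in geometric series, we get $F_0(t)=\sum_\mu e^{-t\mu}$, where $\mu$ runs with multiplicity over the numbers
\[
c(P)+\pi_P+\sum_i\alpha_i\nu_i',\qquad b(P)=0,\quad\alpha_i\in\{0,1,2,\dots\}.
\]
Taking all $\alpha_i\leq k^{1/m}$ shows that each critical point gives more than $k$ such numbers with $\re\mu\leq\Theta$. Only finitely many have $\re\mu\leq3\Theta$, and the others contribute $O(e^{-3\Theta t})$ for $t\geq1$.

Suppose that the conclusion fails. List the numbers $e^{-\mu}$ with $\re\mu\leq3\Theta$, and the numbers $e^{-\lambda_j}$, as $z_1,\dots,z_n$. Give the former the sign $s_i=1$ and the latter the sign $s_i=-1$. Then $n\leq C$, $|z_i|\leq1$, and
\[
U(t):=\sum_is_iz_i^t=O(e^{-3\Theta N})\quad\text{for all integers }t\in[N,2N].
\]
Choose $\varrho\in(e^{-2\Theta},e^{-\Theta})$ at distance at least $1/C$ from all the $|z_i|$. Let $\omega(z)=\prod_i(z-z_i)$, and define
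\[
\Pi(z)=\frac1{2\pi i}\oint\frac{\omega(\zeta)-\omega(z)}{\zeta-z}\,\frac{\zeta^{-N}}{\omega(\zeta)}\,d\zeta,
\]
the integral being over the oriented boundary of the annulus $\varrho<|\zeta|<2$. This is a polynomial $\sum_{j<n}\Pi_jz^j$ with $\Pi_j=O(\varrho^{-N})$. By Cauchy's formula, $z_i^N\Pi(z_i)$ equals $1$ if $|z_i|>\varrho$ and $0$ otherwise. For $N\geq n$ it follows that
\[
\sum_{|z_i|>\varrho}s_i=\sum_{j<n}\Pi_j\,U(N+j)=O(e^{-\Theta N}).
\]
For large $N$ this integer is zero. However, the number of negative signs in the sum lies between $1$ and $k$, while the number of positive signs is either $0$ or larger than $k$. This is a contradiction. \QED

\subsection{Proof of Theorem \ref{th1}}

Put
\[
N=\Big\lfloor\frac{\delta\ell}{2\Theta}\Big\rfloor,\qquad A=\frac{4(m+2)\Theta}\delta=C_mk^{1/m}.
\]
For small $h$ we have $2N\leq\delta\ell$ and $AN\geq(m+2)\ell$. Let $\e\in E_k\cap[h^2,h]$. Then $\re\lambda_k(\e)>A$, and Lemma \ref{spec} gives
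\begin{equation}\label{short}
\Big|Z_\e(t)-\sum_{j<k}e^{-t\lambda_j(\e)}\Big|\leq h\qquad(N\leq t\leq2N).
\end{equation}
In particular $Z_\e(t)\leq k+1$. So Proposition \ref{struct} applies, with $\e$ in place of $h$, for every real $t\in[N,2N]$.

If $b$ has a cycle or a nonhyperbolic critical point, then every long enough interval contains a time $t$ at which $\phi_t$ has a degenerate fixed point. Hence $E_k\cap[h^2,h]$ is empty for small $h$. This proves part 2, and also parts 1 and 3 in that case. From now on there is no cycle and all critical points are hyperbolic, so that $F=F_0$.

Suppose that $\e_1,\e_2\in E_k\cap[h^2,h]$ satisfy $\e_2\geq800m\,\e_1$, and let $t\in[N,2N]$. Apply Proposition \ref{struct} at $\e_2$. Outside the balls $B_P(\e_2^{0.47})$ it gives
\[
S_t\geq\frac{\e_2\log(1/\e_2)}{400}\geq m\,\e_1\log(1/\e_1).
\]
On $B_P(\e_2^{0.47})\setminus B_P(\e_1^{0.47})$ it gives $d_g(x,\phi_t(x))\geq\frac14\e_1^{0.48}$, so that $S_t\geq\e_1^{0.97}$ by (\ref{aS}).

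Now apply Proposition \ref{struct} at $\e_1$. The two lower bounds show that the remainder $R_{\e_1}(t)$ is $O(\e_1^{m/2})$. Together with (\ref{short}) this yields
\[
F_0(t)=\sum_{j<k}e^{-t\lambda_j(\e_1)}+O(h^{1/4})\qquad(N\leq t\leq2N).
\]
Since $e^{-3\Theta N}\geq h^{3\delta/2}$ and $\lambda_0\in[0,1]$, this contradicts Lemma \ref{turan} for small $h$. The bound on the ratio is proved. The bound on the integral follows by summing over the intervals $[h^{2^{j+1}},h^{2^j}]$.

For part 3, fix an integer $N\geq\max(N_0,3)$. For each fixed $t$, the function $S_t$ vanishes only at the critical points, where it has nondegenerate minima. Proposition \ref{gauss} and Laplace's method give $Z_\e(t)\to F_0(t)$ as $\e\to0$. Suppose that
\[
\re\lambda_k(\e)\geq\frac{m}{N-2}\log(1/\e)
\]
along a sequence $\e\to0$. By Lemma \ref{spec}, $F_0(t)-\sum_{j<k}e^{-t\lambda_j(\e)}$ then tends to zero along this sequence, for each integer $t\in[N,2N]$. This contradicts Lemma \ref{turan}. As $N$ is arbitrarily large, part 3 follows. \QED

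\subsection{A uniform estimate for the critical points}

In Theorem \ref{th2} the field may depend on $h$. Its critical points can then be very numerous and almost degenerate, so Lemma \ref{turan} is not sufficient.

\begin{lem}\label{unif}
There is $J$, depending only on $m$, with the following property. Let $c=0$ and let $b$ have finitely many critical points. For every $T>0$ there is $t\in[T/J,2T]$ such that
\[
|F_0(t)-1|\geq e^{-T}/10 .
\]
If $b$ has a sink, $t$ can be chosen so that $F_0(t)\geq1+e^{-T}/10$.
\end{lem}

\Proof Take $J\geq8^m$, and put $t_0=T/J$ and $J'=J/(10\cdot8^m)$.

\emph{First case: some critical point satisfies $\pi_PT\leq J'$.} This includes the case of a sink. By Dirichlet's approximation theorem, there is an integer $1\leq j\leq8^m$ such that, for $t=jt_0$, all the numbers $t\im\nu_i$ are within $\pi/4$ of $2\pi\mathbb Z$. We have $t\leq T$ and $\pi_Pt\leq1/10$. So $r_i=e^{t\re\nu_i}$ lies in $[e^{-T},e^{1/10}]$, and
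\[
|1-e^{t\nu_i}|^2\leq1-r_i(\sqrt2-r_i)\leq1-0.3\,e^{-T}.
\]
Therefore $F_0(t)\geq f_P(t)\geq1+0.15\,e^{-T}$.

\emph{Second case: $\pi_PT>J'$ for every critical point.} We show that, for large $J$, the inequalities $\frac12\leq F_0\leq2$ cannot hold on all of $[t_0,2T]$. Suppose that they do. Then no $\nu_i$ vanishes. Put
\[
g_P(t)=e^{-t\pi_P}\prod_i\max\Big(1,\frac1{t|\nu_i|}\Big).
\]
For $\re z\geq0$ we have $|1-e^{-z}|\leq\min(2,|z|)$. Hence $g_P\leq2^mf_P$, and
\begin{equation}\label{sumg}
\sum_Pg_P(t_0)\leq2^{m+1}.
\end{equation}

In the other direction, there is an absolute constant $C$ such that
\begin{equation}\label{half}
\int_1^2|1-e^{-uz}|^{-1/2}du\leq C\max(1,1/|z|)^{1/2}\qquad(\re z\geq0,\ z\neq0).
\end{equation}
To see this, use $|1-e^{-uz}|\geq C^{-1}\min(1,\dist(uz,2\pi i\mathbb Z))$. The distance is at least $|z|$ if $|z|\leq1$, and at least $\frac12$ if $\re z\geq\frac12$. In the remaining case $|\im z|\geq\frac12$, and the periodic function $\dist(\cdot,2\pi\mathbb Z)^{-1/2}$ is locally integrable.

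Let $q=1/(2m)$. Since $f_P\leq2$, we have $f_P\leq2f_P^q$. H\"older's inequality with $m$ factors and (\ref{half}) give
\[
\frac1T\int_T^{2T}f_P\,dt\leq\frac2T\int_T^{2T}f_P^q\,dt\leq C\,g_P(T)^q .
\]
Next, $g_P(T)\leq g_P(t_0)e^{-\pi_PT/2}$ and $g_P(t_0)\geq e^{-\pi_PT/J}$. As $1/J\leq q/4$, it follows that
\[
g_P(T)^q\leq g_P(t_0)\,e^{\pi_PT(1/J-q/2)}\leq g_P(t_0)\,e^{-qJ'/4}.
\]
Summing over $P$ and using (\ref{sumg}), we obtain $\frac12\leq C\,2^{m+1}e^{-qJ'/4}$. This is false when $J$ is large in terms of $m$. \QED

\subsection{Proof of Theorem \ref{th2}}

Put $T=\delta\ell/2$ and $C_m=2J(m+2)/\delta$. If $\e\in E\cap[h,2h]$, then Lemma \ref{spec} gives
\[
|Z_\e(t)-1|\leq Ch^{-m/2}h^{m+2}\leq h\qquad(T/J\leq t\leq2T).
\]
By Corollary \ref{two}, $F(t)\leq1+Ch^{1/4}$ on this interval. In particular the critical points are finite in number, and $F=F_0$ there.

If two elements of $E\cap[h,2h]$ were at least $h^{9/8}$ apart, the same corollary would give $|F_0-1|\leq Ch^{1/8}$ on $[T/J,2T]$. Since $e^{-T}=h^{\delta/2}$, this contradicts Lemma \ref{unif} for small $h$. All the constants involved depend only on $(V,g)$ and on the constant $K$ of (\ref{H}). Undoing the normalization $\Lambda=1$ gives the stated bound on the diameter.

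If $b$ has a sink, the inequality $F_0\leq1+Ch^{1/4}$ already contradicts Lemma \ref{unif}. If $b$ has a cycle or a nonhyperbolic critical point, then $F$ is infinite somewhere on $[T/J,2T]$ once $h$ is small. In these cases $E\cap[h,2h]$ is empty for small $h$. \QED

\section{Eigenvalues produced by a cycle}

The statement of Theorem \ref{th3} is unchanged by the normalization, so we assume (\ref{H}). Constants may now depend on $b$, $c$ and $\Gamma$.

\subsection{A lower bound for the trace}

\begin{lem}\label{tube}
For every $\eta>0$ there are $s\geq2$ and $C$ such that, for small $\e$ and every positive multiple $t$ of $s$,
\[
Z_\e(t)\geq C^{-1}\e^{-1/2}e^{-t(TP(\Gamma)+\eta)} .
\]
\end{lem}

\Proof Let $s=qT_\Gamma$, where $q$ is a large integer. For $z\in\Gamma$ put $B=D\phi_{T_\Gamma}(z)$ and
\[
Q=Q_s(z)=\sum_{j<q}B^jQ_{T_\Gamma}(z)B^{*j}.
\]
Restricting the integral which defines $Q$ to $[s-1,s]$ and to $[0,1]$ gives $Q\geq C^{-1}I$ and $Q\geq C^{-1}B^qB^{*q}$. Hence $Q^{-1/2}$ and $Q^{-1/2}B^q$ are bounded independently of $q$.

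In a Jordan basis of $B$, the $i$-th diagonal entry of the positive Hermitian matrix of $Q$ is at most $Cq^{2m}\max(1,|\kappa_i|)^{2q}$. By Hadamard's inequality,
\[
\sqrt{\det Q}\leq Cq^{m^2}e^{s\pi_\Gamma}.
\]
These bounds are uniform in $z$, because the maps $B$ at the different points of $\Gamma$ are conjugate by maps which are bounded together with their inverses.

Let $x,y\in B_z(\sqrt\e)$. In normal coordinates at $z$, for fixed $q$ and $\e\to0$, we have $\exp^{-1}_{\phi_s(x)}y=y-B^qx+o(\sqrt\e)$ and $Q_s(x)=Q+o(1)$. Proposition \ref{gauss} gives, for small $\e$ and with $C$ independent of $q$,
\[
p_\e(s,x,y)\geq C^{-1}q^{-m^2}\e^{-m/2}e^{-s\,TP(\Gamma)} .
\]
Fix $q$ so large that the right side is at least $e^{-s(TP(\Gamma)+\eta)}/\operatorname{vol}B_z(\sqrt\e)$. In the semigroup identity, restrict all the intermediate points to $B_z(\sqrt\e)$. For every multiple $t$ of $s$ this gives
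\[
p_\e(t,x,x)\geq C^{-1}\e^{-m/2}e^{-t(TP(\Gamma)+\eta)} .
\]
The bound holds on the $\sqrt\e$-neighborhood of $\Gamma$, whose volume is at least $C^{-1}\e^{(m-1)/2}$. \QED

\subsection{Proof of Theorem \ref{th3}}

For $A>0$ and $t\geq2$, Lemma \ref{spec} gives
\[
e^{t\lambda_0}Z_\e(t)\leq N_\e(A)+C\e^{-m/2}e^{-At},
\]
where $C$ now depends on $A$. Letting $t\to\infty$ in Lemma \ref{tube} shows that $\lambda_0(\e)\leq TP(\Gamma)+\eta$ for small $\e$. Hence $d_\Gamma\geq0$.

Let $A>m\,d_\Gamma$, and take $\eta$ so small that $d=d_\Gamma+2\eta$ satisfies $A>md$. For small $\e$ and every positive multiple $t$ of $s$,
\[
C^{-1}\e^{-1/2}e^{-td}\leq N_\e(A)+C\e^{-m/2}e^{-At}.
\]
Choose the first $t$ for which the last term is at most half of the left side. Then
\[
t=\frac{m-1}{2(A-d)}\log(1/\e)+O(1),
\]
and so
\[
\log N_\e(A)\geq\frac{A-md}{2(A-d)}\log(1/\e)-O(1).
\]
It remains to let $\eta\to0$. If $c=0$, then $\lambda_0=0$ and $d_\Gamma=\pi_\Gamma$, which gives the last statement. \QED

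\section{Time-periodic fields and passive scalars}

For a periodic field the trace is available only at multiples of the period, and the closed orbits need not be degenerate. For a hyperbolic automorphism of the torus, for instance, $F$ is identically $1$. We show that almost surely $F(t)$ does not come very close to $1$.

\subsection{A probability estimate}

Fix $K$. For a positive multiple $t=n\tau$ of the period, let $\mathcal E_t$ be the event
\[
\|b\|_{C^3}\leq K,\qquad\|\nabla b\|_\infty\leq1,\qquad F(2t)\leq2,\qquad|F(t)-1|\leq e^{-Dt}.
\]

\begin{lem}\label{prob}
If $D$ is large enough in terms of $m$ and $s$, then $\mathbf P(\mathcal E_t)=O(e^{-t})$.
\end{lem}

\Proof We write $X\lesssim Y$ if $X\leq Ce^{C't}Y$, where $C'$ depends only on $m$ and $s$, while $C$ may also depend on $(V,g)$, $K$, $\tau$ and $\mathbf P$. Neither depends on $D$. By Gronwall's lemma, the derivatives of $\phi_t$ up to order three are $\lesssim1$.

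\emph{Step 1: the fixed points.} Let $b\in\mathcal E_t$. If $\phi_t(P)=P$ and $B=D\phi_t(P)$, then $|\det(I-B)|$ and $|\det(I-B^2)|$ are at least $\frac12$. Hence
\begin{equation}\label{pm}
\|(I-B)^{-1}\|\lesssim1,\qquad\|(I+B)^{-1}\|\lesssim1 .
\end{equation}
Consequently the fixed points of $\phi_t$ are at mutual distances $\gtrsim1$, and their number is $\lesssim1$. There is at least one, since $F(t)>0$. We fix such a point $P$.

Suppose that $(I-B)^{-1}$ is within $\eta$ of a real scalar matrix. Unless $\eta\gtrsim1$, it follows that $B$ is at distance $\lesssim\eta$ from a scalar matrix. As $\det B=1$, it is then at distance $\lesssim\eta$ from $I$ or $-I$, and (\ref{pm}) gives $\eta\gtrsim1$ after all. So there is an element $H$ of a fixed basis of the traceless matrices for which
\begin{equation}\label{trH}
\frac{|\tr((I-B)^{-1}H)|}{|\det(I-B)|}\gtrsim1 .
\end{equation}

\emph{Step 2: a family of perturbations.} Fix a finite atlas in which $dV_g$ is Lebesgue measure. For each $H$, fix a smooth divergence-free field $Y_H$ on $\mathbb R^m$ which equals $Hx$ for $|x|\leq1$ and vanishes for $|x|\geq2$. It is obtained by cutting off a primitive of the corresponding closed $(m-1)$-form. Let $\psi\geq0$ be smooth, supported in $(0,1)$ and of integral $1$. For $0\leq t'<\tau$ put
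\[
\beta(t',x)=\psi(t'/\sigma)\,r\,Y_H\big((x-z)/r\big),
\]
and extend $\beta$ periodically in $t'$. Here $r\gtrsim1$ is much smaller than the lower bound for the distances in Step 1. The number $\sigma\gtrsim1$ is much smaller than $r/K$ and will be fixed in Step 3. The center $z$ runs over grids of mesh $\sigma$ in compact parts of the charts which cover $V$.

This family does not depend on $b$. It has $\lesssim1$ members, and each satisfies $\|\beta\|_{C^s}\lesssim1$. By the closed graph theorem, their Cameron--Martin norms are also $\lesssim1$.

\emph{Step 3: the derivative of $F$.} By (\ref{pm}) and the implicit function theorem, there is $u_0\gtrsim1$ such that every fixed point of $\phi_t$ has a locally unique continuation to the fields $b+u\beta$, $|u|\leq u_0$. Let $F^*(u)$ be the sum which defines $F(t)$, restricted to these continuations. Then $|(F^*)''|\lesssim1$.

Choose $H$ as in (\ref{trH}) and $z$ within $O(\sigma)$ of $P$. The map $\phi_\tau$ permutes the fixed points of $\phi_t$. During $[j\tau,j\tau+\sigma]$, the trajectory of a fixed point $P'$ meets the support of $\beta$ only if $\phi_{j\tau}(P')=P$. There are exactly $n$ such pairs $(P',j)$ with $0\leq j<n$.

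Along such a passage $\beta=O(\sigma)$ and $D\beta=\psi H$. So the first variation of the trajectories, and of the fixed points, is $\lesssim\sigma^2$. With $\Phi=D\phi_{j\tau}(P')$, we have $D\phi_t(P')=\Phi^{-1}B\Phi$. The passage contributes $\sigma\,\Phi^{-1}BH\Phi$ to the first variation of this matrix, with an error $\lesssim\sigma^2$. Since $(I-B)^{-1}B=(I-B)^{-1}-I$ and $\tr H=0$, we obtain
\[
\Big|(F^*)'(0)-n\sigma\,\frac{\tr((I-B)^{-1}H)}{|\det(I-B)|}\Big|\lesssim\sigma^2 .
\]
The constants here do not depend on the choice of $r$ and $\sigma$. By (\ref{trH}), we can therefore fix $\sigma\gtrsim1$ and $\rho\gtrsim1$, independent of $b$, such that $|(F^*)'(0)|\geq2\rho$. Decreasing $u_0\gtrsim1$, we get $|(F^*)'|\geq\rho$ on $[-u_0,u_0]$.

\emph{Step 4: integration.} Let $\mathcal E_t(\beta)$ be the part of $\mathcal E_t$ on which $|(F^*)'(0)|\geq2\rho$ for the direction $\beta$. By Step 3 these sets cover $\mathcal E_t$.

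Suppose that $b$ and $b+u\beta$ both lie in $\mathcal E_t(\beta)$, with $|u|\leq u_0$. The fixed points of the second field satisfy (\ref{pm}) too, so they can be continued back to $b$. By local uniqueness they are all counted in $F^*(u)$. Thus $F^*(0)$ and $F^*(u)$ are both within $e^{-Dt}$ of $1$, and $|u|\leq2e^{-Dt}/\rho$.

A line parallel to $\beta$ meets $\{\|b\|_{C^3}\leq K\}$ in a parameter interval of bounded length. Cutting it into pieces of length $u_0$, we see that the line meets $\mathcal E_t(\beta)$ in a set of length $\lesssim e^{-Dt}$. The conditional measures of $\mathbf P$ on these lines are Gaussian, and their standard deviation is the inverse of the Cameron--Martin norm of $\beta$ \cite{Bo}. Their densities are therefore $\lesssim1$. Summing over $\beta$ gives $\mathbf P(\mathcal E_t)\lesssim e^{-Dt}$, which proves the lemma. \QED

\subsection{Proofs of Theorem \ref{th4} and Corollary \ref{batch}}

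\noindent\textbf{Proof of Theorem \ref{th4}.} Almost surely there is a rational $\Lambda>0$ with $\Lambda/2\leq\|\nabla b\|_\infty\leq\Lambda$. For each such $\Lambda$, the change of time which makes $\Lambda=1$ transforms $\mathbf P$ into a measure of the same kind, with another period. So it suffices to treat the fields with $\|\nabla b\|_\infty\leq1$ and $\|b\|_{C^3}\leq K$, for a fixed integer $K$. By Lemma \ref{prob} and the Borel--Cantelli lemma, almost every such field lies in only finitely many $\mathcal E_t$.

Put $\delta'=\min(\delta/2,1/(9D))$ and $A=2(m+2)/\delta'$. Given a small $h$, let $t$ be the largest multiple of the period with $t\leq\delta'\ell$. If $\e\in[h,2h]$ and $\gamma(\e)>A$, then by Lemma \ref{spec} both $Z_\e(t)$ and $Z_\e(2t)$ are within $h$ of $1$. If two such values of $\e$ are at least $h^{9/8}$ apart, Corollary \ref{two} gives
\[
F(2t)\leq2,\qquad|F(t)-1|\leq Ch^{1/8}\leq h^{1/9}\leq e^{-Dt}.
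\]
Then $b\in\mathcal E_t$, which is impossible for small $h$. Summing over dyadic intervals completes the proof. \QED

\bigskip

\noindent\textbf{Proof of Corollary \ref{batch}.} Since $\gamma=\gamma(\e)$ is finite, there is an eigenvalue with real part $\gamma$. Exclude the data which lie in the kernel of its spectral projector. For the other data of mean zero, this finite-dimensional component bounds $\|\theta(t)\|_{L^2}$ from below, and the spectral radius formula bounds it from above. Hence $t^{-1}\log\|\theta(t)\|_{L^2}\to-\gamma\geq-C\Lambda$.

Put $q=\|\nabla\theta\|^2_{L^2}/\|\theta\|^2_{L^2}$. The energy identity reads $\frac d{dt}\log\|\theta\|_{L^2}=-\e q$. So the time average of $q$ tends to $\gamma/\e$. By interpolation, $\|\theta\|_{\dot H^{-1}}/\|\theta\|_{L^2}\geq q^{-1/2}$. The second inequality now follows from the convexity of $q\mapsto q^{-1/2}$. \QED

\section{Open questions}\label{open}

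\subsection{The exceptional values of $\e$}

We do not know whether exceptional values really occur. In Theorem \ref{th2} they can accumulate at $0$ only if $b$ has no cycle, no sink and no nonhyperbolic critical point. At such a value, the trajectories which almost close up would have to supply the amount $1-F(t)$, up to a power of $\e$, for every $t$ in a long interval. Our argument shows that this coincidence is destroyed by a very small change of $\e$, but does not exclude it.

\subsection{Rougher fields and general time dependence}

The Batchelor scale conjecture makes sense for Lipschitz fields. Our bounds involve only the stretching rate, but the threshold $h_0$ depends on the $C^2$ norm, and the Lipschitz case is not covered. Nor do we know whether Theorem \ref{th4} holds for every periodic field. The example of the toral automorphism indicates that a proof would have to use the isotopy between the period map and the identity.

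\subsection{Limit measures of the other eigenfunctions}

By Theorem \ref{th3}, every cycle produces many eigenvalues in a strip, even when the topological pressure is not attained on it. It would be interesting to know whether some of the corresponding eigenfunctions charge that cycle, and what the best replacement for the factor $m$ is.

\subsection{Appendix: proof of Proposition \ref{gauss}}

Let $\mathcal P$ be the operator on the left side of (\ref{fpe}). Fix $x$, choose a parallel orthonormal frame along $x_t$, and use the moving normal coordinates $y=\exp_{x_t}v$. Let $B_t$ be the matrix of $\nabla b$ at $(t,x_t)$. In these coordinates:
\begin{itemize}
\item the metric is $I+O(|v|^2)$, and its first derivatives are $O(|v|)$;
\item $b=b(t,x_t)+B_tv+O(|v|^2)$ and $\dv b=\tr B_t+O(|v|)$;
\item at fixed $y$, $\partial_tv=-b(t,x_t)+O(|v|^2)$, by the Jacobi equation.
\end{itemize}
Therefore $\mathcal P=\mathcal P_0+\mathcal R$, where
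\begin{align*}
\mathcal P_0f&=\partial_tf-\e\Delta_vf+\dv_v(fB_tv)+c(x_t)f,\\
|\mathcal Rf|&\leq C\big(\e|v|^2|\partial_v^2f|+(\e|v|+|v|^2)|\partial_vf|+|v||f|\big).
\end{align*}
Write $G=G_\e(t,x,\cdot)=\chi(|v|)G_0$. Since $\dot Q_t=I+B_tQ_t+Q_tB_t^*$, the Gaussian $G_0$ solves the Ornstein--Uhlenbeck equation $\mathcal P_0G_0=0$.

Put $r^2=\langle Q_t^{-1}v,v\rangle/\e$. By (\ref{Q}),
\[
|v|\leq C\sqrt{\e\underline t}\,e^tr,\qquad
|\partial_vG_0|\leq\frac{Cr}{\sqrt{\e\underline t}}\,G_0,\qquad
|\partial_v^2G_0|\leq\frac{C(1+r^2)}{\e\underline t}\,G_0 .
\]
As $e^{2t}\leq\e^{-1/10}$, we obtain
\[
|\mathcal RG_0|\leq C\e^{1/2}e^{2t}(1+r)^4G_0\leq C\e^{2/5}(1+r)^4G_0 .
\]

In the region $r\leq\e^{-1/40}\underline t^{-1/8}$ the vector $v$ is small, so $\chi=1$ and
\[
|\mathcal PG|\leq C\e^{3/10}\underline t^{-1/2}G .
\]
In the complementary region we have $\e^{-1}\leq r^{40}$ and $\underline t^{-1}\leq r^8$. There $\mathcal PG$, including the terms which come from the cut-off, is bounded by a constant times a power of $r$ times $e^{-r^2/4}$. It is thus $O(\e^n)$ for every $n$. So on all of $V$,
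\[
|\mathcal PG|\leq\dot\eta(t)\,G+C_n\e^n,\qquad\eta(t)=C\e^{3/10}\int_0^t\min(u,1)^{-1/2}du .
\]
For small $\e$ we have $\eta(t)\leq\frac12\e^{1/4}$ on the time interval considered. Consequently
\[
\mathcal P(e^\eta G)\geq-2C_n\e^n,\qquad\mathcal P(e^{-\eta}G)\leq C_n\e^n .
\]

Let $U(t,s)$ be the propagator of (\ref{fpe}). It preserves positivity. By the maximum principle, its norm on $L^\infty$ is at most $e^{C(t-s)}\leq\e^{-C}$. For $f=e^{\pm\eta}G$, Duhamel's formula reads
\[
f(t)=U(t,s)f(s)+\int_s^tU(t,u)\,\mathcal Pf(u)\,du .
\]
As $s\to0$, the measure $f(s)\,dV_g$ tends to $\delta_x$. The kernel of $U(t,s)$ is continuous for $s<t$, so the first term tends to $p_\e(t,x,\cdot)$. Taking $n$ large, we conclude that
\[
e^{-\eta}G-\e\leq p_\e(t,x,\cdot)\leq e^\eta G+\e .
\]
This proves the proposition. \QED

\end{document}
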